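\documentclass[11pt]{amsart}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}

\title{The Hamilton-Tian Conjecture for the Sasaki-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We strengthen the Perelman-type estimates of Collins and He for the Sasaki-Ricci flow to a uniform Kato bound for the Ricci curvature and a non-collapsing theorem for the full metric. We then prove that, in the positive case, the flow converges as $t\to\infty$ to a Sasaki-Ricci soliton which is smooth away from a closed set of codimension at least four. The limit is the link of an affine cone with log terminal singularities, and it does not depend on the initial metric. There is no restriction on the dimension or on the Reeb field.
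\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

When the Reeb field of a Sasaki manifold is quasi-regular, the transverse geometry is that of a K\"ahler orbifold. Irregular Reeb fields have no such quotient, and the Einstein metrics of \cite{GMSW} show that they cannot be ignored. The Sasaki-Ricci flow of Smoczyk, Wang and Zhang \cite{SWZ} applies to all Reeb fields. They conjectured that, when the basic first Chern class is positive, it converges in a suitable sense to a Sasaki-Ricci soliton, as defined in \cite{FOW}. The K\"ahler analogue is the Hamilton-Tian conjecture. It was proved in complex dimension three in \cite{TZ} and in general in \cite{CW,Bam}. Uniqueness of the K\"ahler limit is due to \cite{CSW}, and its independence of the initial metric to \cite{HL2,WZ}.

In the Sasaki case, Collins \cite[Theorem 1.3]{Col} bounded the transverse scalar curvature, the $C^1$ norm of the Ricci potential and the transverse diameter along the flow. He \cite{He} obtained these bounds independently, together with a bound for the diameter. Convergence is known under positivity of the transverse bisectional curvature \cite{HeSun,WangZhang}, and when there is a Sasaki-Einstein metric and no transverse holomorphic vector field \cite{CJ}. To our knowledge the best general results are those of D.-C.~Chang, S.-C.~Chang, Han, Lin and Wu \cite{CCHLW,CHLW}. They give subsequential convergence for quasi-regular structures of dimension at most seven, and in dimension five under a condition on the singularities of the foliation. We prove the conjecture in all dimensions and for all Reeb fields, without passing to subsequences.

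Throughout, $S$ is a compact connected Sasaki manifold of dimension $2n+1\geq3$, and the transverse Ricci form is cohomologous to $\kappa\omega$, where $\omega=\frac12d\eta$ and $\kappa>0$. After a transverse homothety we take $\kappa=2n+2$. The flow is
\[
\partial_t g^T=-\Ric^T+\kappa g^T .
\]
In \S2 we fix notation and recall the theory of Kato bounds. In \S3 and \S4 we prove the following improvement of the estimates of \cite{Col,He}. Here balls, curvature and the heat kernel $p_s$ are those of the full metric $g(t)$ at a fixed time.

\begin{Theorem}\label{thm1}
Let $g(t)$ be a Sasaki-Ricci flow on $S$. There are positive constants $\epsilon,C,C_k$ such that for all $t\geq1$, $x\in S$ and $0<\rho,\tau\leq\epsilon$,
\[
\int_0^\tau\!\!\int_S p_s(x,\cdot)\,|\Ric|\,dV\,ds\leq C\sqrt\tau,\qquad
C^{-1}\rho^{2n+1}\leq \Vol B(x,\rho)\leq C\rho^{2n+1}.
\]
If $\Vol B(x,\rho)$ is at least $1-\epsilon$ times its Euclidean value, then $|\nabla^kRm|\leq C_k\rho^{-2-k}$ on $B(x,\rho/C)$ for every $k\geq0$.
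\end{Theorem}

In \S4 we deduce that subsequential limits are solitons with small singular sets, and in \S5 that their cones are algebraic. In \S6 we attach a valuation to the flow and show that it does not depend on the initial metric. In \S7 we complete the proof of our main result.

\begin{Theorem}\label{main}
Let $g(t)$ be a Sasaki-Ricci flow on $S$, and let $Y$ be the affine cone over $S$. As $t\to\infty$, $(S,g(t))$ converges in the Gromov-Hausdorff sense to a compact metric space $Z$ with the following properties.
\begin{enumerate}
\item[(i)] Outside a closed set of Hausdorff dimension at most $2n-3$, $Z$ is a connected smooth Sasaki manifold $Z_\reg$ of dimension $2n+1$, whose metric completion is $Z$. The Sasaki structures and Ricci potentials converge on $Z_\reg$ in the smooth Cheeger-Gromov sense, and the limit satisfies
\[
\Ric^T+\nabla^T\nabla^Tu=\kappa g^T .
\]
\item[(ii)] The metric cone $C(Z)$ is homeomorphic to a normal affine variety $V$ with log terminal singularities, which is a flat degeneration of $Y$. Away from the vertex, the smooth locus of $V$ is the cone over $Z_\reg$.
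\item[(iii)] The space $Z$ and its Sasaki structure depend only on $Y$ and the Reeb field $\xi$, and not on the initial metric.
\end{enumerate}
\end{Theorem}

The flow starting at a soliton moves by automorphisms of $Y$. Thus (iii) gives the following extension of the convergence statement of \cite{CJ}; see \cite{DeSz} for the K\"ahler case.

\begin{corollary}
If $(Y,\xi)$ admits a Sasaki-Ricci soliton, then the flow from any initial metric converges to it smoothly, modulo diffeomorphisms.
\end{corollary}

\begin{remark}
Several ideas below come from the K\"ahler case. Tian, Q.~Zhang, Z.~Zhang, M.~Zhu and X.~Zhu \cite{TZZZZ} proved the Hamilton-Tian conjecture by applying Kato-type bounds and Cheeger-Colding theory to individual time slices. This point of view suits us because $g(t)$ is not a Ricci flow on any compact manifold. Section 5 and the slice argument in \S7 follow Donaldson and Sun \cite{DS1,DS2}. The filtration in \S6 is that of \cite{CSW}. Our proof of its uniqueness is an analytic version of the convexity arguments of \cite{HL2,BLXZ}. Paths of initial metrics were used in \cite{WZ}.
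\end{remark}

\section{Background}

\subsection{Sasaki manifolds and their cones}
We refer to \cite{BG,Col} for the basic definitions. Put $m=n+1$ and $N=2n+1$, so that $\kappa=2m$. The cone $Y^*=\R_{>0}\times S$ has K\"ahler form $\omega_Y=\frac14dd^cr^2$, where $d^c=i(\bar\partial-\partial)$. We have $\eta=d^c\log r$ and $\omega=\ddb\log r$. The tensors $\Phi=\nabla\xi$ and $\nabla\Phi$ are bounded in terms of $n$, and $Rm-Rm^T$ is a universal expression in $g,\eta,\Phi$. The Sasaki metrics with the same cone and Reeb field are those with radial function $re^\varphi$, where $\varphi$ is basic and $\omega+\ddb\varphi>0$.

The Ricci potential is the basic function $u$ with
\[
\Ric(\omega)+\ddb u=\kappa\omega,\qquad \int_Se^{-u}dV=1 .
\]
Thus $R^T=2n\kappa-\Delta u$. We write $d\mu=e^{-u}dV$, $a=\int u\,d\mu$ and $\hat u=u-a$. The Ricci form of the cone is $-\ddb u$, so the volume form
\[
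\nu=e^{-u}dV_Y=r^{2m-1}dr\,d\mu
\]
is flat. The order $q$ of $\pi_1(S)$ is finite, since $S$ carries a metric of positive Ricci curvature \cite[\S7.5]{BG}. Hence $\nu=|\Omega|^{2/q}$ for a nowhere vanishing holomorphic section $\Omega$ of $qK_{Y^*}$.

The space $Y=Y^*\cup\{0\}$ is a normal affine variety \cite{vC}. Its coordinate ring is $\cO=\bigoplus_{\lambda\geq0}\cO_\lambda$, where $\xi F=i\lambda F$ on $\cO_\lambda$. We call $\lambda$ the weight. Approximating $\xi$ by a rational vector in the torus it generates, we fix an additive function $\deg$ on the weights. Its values on nonzero weights are positive integers with no common factor.

We identify $F\in\cO_\lambda$ with the function $f=r^{-\lambda}F$ on $S$. It satisfies $\bar\partial_bf=0$ and $-\Delta f=\lambda(\lambda+2n)f$. Norms on $S$ are taken in $L^2(\mu)$. We put $\Box=\frac12\Delta$ and $L=\bar\partial_b^*\bar\partial_b$, so that $Lu=|\partial u|^2-\Box u$.

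\begin{Lemma}\label{bochner}
Let $f$ be smooth with $\xi f=i\lambda f$, $\lambda\geq0$, and let $P$ be the orthogonal projection onto $\cO_\lambda$. Then
\[
\|Lf\|^2=\|\bar\nabla\bar\nabla f\|^2+2(\lambda+m)\|\bar\partial_bf\|^2,\qquad
2(\lambda+m)\|f-Pf\|^2\leq\|\bar\partial_bf\|^2 .
\]
\end{Lemma}
For $\lambda=0$ the inequality is the weighted Poincar\'e inequality of \cite{Col}. We prove the lemma in the appendix.

\subsection{The Sasaki-Ricci flow}
We keep $Y$ and $\xi$ fixed and evolve the radial function by $\partial_t\log r=\hat u$. The solution exists for all time \cite{SWZ}, the volume is constant, and
\begin{equation}\label{evol}
\dot\omega=\ddb u,\qquad \dot u=\Box u+\kappa\hat u,\qquad \partial_t\,d\mu=-\kappa\hat u\,d\mu,\qquad \dot a=\|\bar\partial u\|^2-\kappa\|\hat u\|^2\geq0 .
\end{equation}
In particular $\nu$ does not depend on $t$. In our normalization, the monotonicity of the transverse entropy \cite[\S5]{Col} says that $\mu^T(g(t),\tau(t))$ is nondecreasing when $\tau>0$ and $\dot\tau=\kappa\tau-\frac12$.

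\subsection{Kato bounds}
For a closed Riemannian $N$-manifold put
\[
\mathsf k(\tau)=\sup_x\int_0^\tau\!\!\int p_s(x,\cdot)\,|\Ric|\,dV\,ds .
\]
Let $\mathcal V(x,\rho)$ be the volume of $B(x,\rho)$ divided by its Euclidean value. We use the following results of Carron, Mondello and Tewodrose.

\begin{Theorem}[\cite{Car,CMT1,CMT2,CMT3}]\label{kato}
\
\begin{enumerate}
\item[(i)] Suppose $\mathsf k(\tau)\leq1/(16N)$. Then for $s\leq\tau$,
\[
e^{-2}\frac{|\nabla p_s|^2}{p_s}-\partial_sp_s\leq\frac{e^2N}{2s}\,p_s,\qquad
p_s+\sqrt s\,|\nabla p_s|\leq\frac{C(N)e^{-d^2/5s}}{\Vol B(x,\sqrt s)} .
\]
Volume doubling and the Poincar\'e inequality hold up to scale $\sqrt\tau$, with constants $C(N)$. Moreover, there is a function $0\leq h\leq4\mathsf k(\tau)$ such that $(e^{2h}g,e^{2h}dV)$ is an $RCD(-1/\tau,3N)$ space.
\item[(ii)] Suppose $\mathsf k(\tau)\leq A\sqrt\tau\leq1/(16N)$ for all $\tau\leq\tau_0$. Then $\mathcal V(x,\rho')\leq e^{C(N,A)\rho'}\mathcal V(x,\rho)$ whenever $2\rho\leq\rho'\leq\sqrt{\tau_0}$.
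\item[(iii)] Consider a pointed Gromov-Hausdorff limit of a non-collapsed sequence satisfying the hypothesis of (ii) uniformly. The volume measures converge to $\cH^N$, and all tangent cones are $RCD(0,N)$ metric cones. The points with no tangent cone splitting off $\R^{k+1}$ form a set of Hausdorff dimension at most $k$. The points with no Euclidean tangent cone form a set of dimension at most $N-2$.
\end{enumerate}
\end{Theorem}

\section{Bounds along the Sasaki-Ricci flow}

To prove Theorem~\ref{main}(iii) we join two initial metrics by the path $re^{\sigma\varphi}$, $\sigma\in[0,1]$, and consider all the flows $g_\sigma(t)$ together. A \emph{slice} is a metric $g_\sigma(t)$ with $t\geq1$. Constants are independent of $\sigma$ and $t$. We first check that the estimates of \cite{Col,He} are uniform in $\sigma$. For this we use Herbst's argument in place of Perelman's argument by contradiction.

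\begin{prop}\label{perelman}
We have $|u|+|\nabla u|+|\Delta u|+\operatorname{diam}(S,g_\sigma(t))\leq C$.
\end{prop}
\begin{proof}
We may assume $t\geq1$. If $\tau(t)\in(0,1]$, then $\tau(0)$ lies in a fixed compact subset of $(0,\infty)$. So $\mu^T(g_\sigma(t),\tau)\geq-C$ for $\tau\in(0,1]$. That is,
\begin{equation}\label{lsi}
\int\phi^2\log\phi^2\,dV\leq\tau\,\mathcal E(\phi)-n\log\tau+C,\qquad \mathcal E(\phi)=\int(4|\nabla\phi|^2+R^T\phi^2)\,dV,
\end{equation}
for basic Lipschitz $\phi$ with $\int\phi^2dV=1$. Suppose that $h$ is basic and Lipschitz, and that $\mathcal E(e^{ph/2})\leq Cp^2\int e^{ph}dV$ for all $p\geq1$. Put $F(p)=\log\int e^{ph}dV$. Then \eqref{lsi} with $\tau=p^{-2}$ gives $(F/p)'\leq(C+2n\log p)/p^2$. Integrating over $[1,\infty)$, we get
\begin{equation}\label{herbst}
\sup e^h\leq C\int e^h\,dV .
\end{equation}

The maximum principle gives $R^T\geq-C$, so $\Delta u\leq C$. Since
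\[
\mathcal E(e^{-pu/2})=\int\big((p-1)\Delta u+2n\kappa\big)e^{-pu}dV,
\]
we may take $h=-u$, and this yields $u\geq-C$. The quantity $a$ is bounded, being nondecreasing and at most $\log\Vol(S)$. Hence
\[
|\nabla u|^2+|R^T|\leq C(u+C)
\]
by \cite[Proposition 6.1]{Col}. That estimate is a maximum principle argument from \cite{ST}, which uses only these bounds and the data at $t=1$.

Now let $\psi$ be basic and Lipschitz with $|\nabla\psi|+|\langle\nabla u,\nabla\psi\rangle|\leq C$, and let $l$ be a value of $\psi$. Integrating the term $\Delta u$ by parts shows that \eqref{herbst} applies to $h=-|\psi-l|$. So $\int e^{-|\psi-l|}dV\geq C^{-1}$. Integration in $l$ gives $\operatorname{osc}\psi\leq2C\Vol(S)$.

Taking $\psi=\log(u+2C)$ bounds $u$, because $\min u\leq\log\Vol(S)$. The bounds for $\nabla u$ and $\Delta u$ follow. Finally, $S$ has a closed Reeb orbit \cite[\S7.4]{BG}, whose length is its period and so is fixed. Taking $\psi$ to be the distance to this orbit bounds the diameter.
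\end{proof}

In the next lemma it is important that $\phi$ need not be basic.

\begin{Lemma}\label{form}
For every real smooth function $\phi$ on a slice,
\[
\int|\Ric|^2\phi^2\,dV\leq C\int(|\nabla\phi|^2+\phi^2)\,dV .
\]
\end{Lemma}
\begin{proof}
It suffices to treat $\alpha=\ddb u=\frac12dd^cu$ in place of $\Ric$. For $n=1$ this form is bounded. For $n\geq2$ we have $n(n-1)\alpha^2\wedge\omega^{n-2}=((\Box u)^2-|\alpha|^2)\,\omega^n$. By Stokes' theorem,
\[
\int\phi^2\alpha^2\wedge\omega^{n-2}\wedge\eta=-\int\phi\,d\phi\wedge d^cu\wedge\alpha\wedge\omega^{n-2}\wedge\eta ,
\]
since the term containing $d\eta$ involves a basic form of degree $2n+1$ and vanishes. Thus
\[
\int|\alpha|^2\phi^2\leq\int(\Box u)^2\phi^2+C\int|\nabla u|\,|\alpha|\,|\phi|\,|\nabla\phi| .
\]
Now apply Proposition~\ref{perelman} and the Cauchy-Schwarz inequality.
\end{proof}

\begin{prop}\label{noncollapse}
There is $\tau_0>0$ such that every slice satisfies $\mathsf k(\tau)\leq C\sqrt\tau\leq1/(16N)$ for $\tau\leq\tau_0$, and $C^{-1}\leq\mathcal V(x,\rho)\leq C$ for $\rho\leq1$.
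\end{prop}
\begin{proof}
Suppose $\tau\leq1$ and $\mathsf k(\tau)\leq1/(16N)$. Integrating the first inequality of Theorem~\ref{kato}(i) gives $\int|\nabla p_s|^2/p_s\leq C/s$ for $s\leq\tau$. By Lemma~\ref{form} with $\phi=\sqrt{p_s}$,
\[
\int p_s|\Ric|\leq\Big(\int p_s|\Ric|^2\Big)^{1/2}\leq Cs^{-1/2}.
\]
Hence $\mathsf k(\tau)\leq C_1\sqrt\tau$. The function $\mathsf k$ is continuous and $\mathsf k(0)=0$, so it cannot reach $1/(16N)$ before the time $\tau_0=\min\{1,(16NC_1)^{-2}\}$.

The volume of $S$ is fixed and its diameter is bounded. Doubling therefore gives $\Vol B(x,\sqrt{\tau_0})\geq C^{-1}$ for all $x$. Both volume bounds now follow from Theorem~\ref{kato}(ii), since $\mathcal V(x,\rho)\to1$ as $\rho\to0$.
\end{proof}

\section{Regularity of the Limit Spaces}

\begin{prop}\label{epsreg}
There is $\epsilon>0$ with the following property. If $\rho\leq\epsilon$ and $\mathcal V(x,\rho)\geq1-\epsilon$ on a slice, then $|\nabla^kRm|\leq C_k\rho^{-2-k}$ on $B(x,\rho/C)$ for all $k$.
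\end{prop}
\begin{proof}
\emph{Step 1.} We follow Anderson \cite{And} to show that, for small $\epsilon$, the $C^{1,1/2}$ harmonic radius satisfies $r_h(x)\geq\epsilon\rho$. Otherwise there are counterexamples $x_i,\rho_i$ with $\epsilon_i\to0$. Let $B_i=B(x_i,\sqrt{\epsilon_i}\rho_i)$. By Theorem~\ref{kato}(ii), $\mathcal V(y,\rho)\geq1-o(1)$ for all $y\in B_i$ and $\rho\leq\rho_i/2$.

Choose $y_i\in B_i$ minimizing $r_h(y)/d(y,\partial B_i)$, and divide distances by $\delta_i=r_h(y_i)$. The harmonic radius is now $1$ at $y_i$, and at least $1/2$ on balls about $y_i$ whose radii tend to infinity. The function $\tilde u=(u-u(y_i))/\delta_i$ has bounded gradient and Laplacian in the rescaled metric. So $\nabla^2\tilde u$ is bounded in $L^p_{loc}$ for every $p<\infty$. Since $|\Ric|\leq C\delta_i^2+C\delta_i|\nabla^2\tilde u|$, the Ricci curvature tends to zero in $L^p_{loc}$.

A subsequence therefore converges in $C^{1,\beta}$, for all $\beta<1$, to a complete Ricci-flat manifold with $\mathcal V\geq1$. This limit is $\R^N$, which contradicts the continuity of the harmonic radius.

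\emph{Step 2.} Divide distances by $\rho'=\delta\epsilon\rho$, with $\delta$ small. Below, ``small'' means tending to zero with $\delta$. In harmonic coordinates on a large ball, $g$, $\Phi$ and the unit Reeb field differ from constant tensors by terms that are small in $C^{1,1/2}$. Take a coordinate hyperplane transverse to $\xi$. The Newlander-Nirenberg theorem with estimates \cite{HT} gives holomorphic coordinates $z$ on it in which the transverse form differs from $\ddb|z|^2$ by a $C^0$-small form. So on the unit ball it has a potential $\psi_0$ with $\psi_0-|z|^2$ small in $C^0$.

The forms $(1-\kappa s)\,\omega(t-\kappa^{-1}\log(1-\kappa s))$ solve the unnormalized K\"ahler-Ricci flow on this ball. Let $\tilde g_{j\bar k}(s)$, $s\in[-1,0]$, be their parabolic rescaling by $\rho'$. The scalar curvature bound gives $|\partial_s\log\det\tilde g|\leq C\rho'^2$. Hence $\log\det\tilde g$ is small on the whole parabolic cylinder. The function
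\[
\psi(s)=\psi_0+\int_0^s\log\det\tilde g
\]
satisfies $\psi_{j\bar k}=\tilde g_{j\bar k}$. So it solves $\partial_s\psi=\log\det\psi_{j\bar k}$, and it is $C^0$-close to the stationary solution $|z|^2$.

We apply Wang's parabolic version of Savin's theorem \cite[Corollary 1.2]{W1}. It concerns parabolic equations whose operator is smooth and uniformly elliptic near a given smooth solution. It states that a solution sufficiently close to the given one in $C^0$ is close to it in $C^2$, and bounded in $C^{2,\alpha}$, on the half cylinder. (We can define our operator on all matrices by setting it equal to $-1$ where the complex Hessian is not positive or $\log\det<-1$.) Schauder theory now bounds all derivatives of $\tilde g(0)$, and hence those of $Rm^T$ and $Rm$.
\end{proof}

Propositions~\ref{noncollapse} and~\ref{epsreg} prove Theorem~\ref{thm1}.

A \emph{limit space} is a pointed limit of $(S,\delta_i^{-2}g_i)$, where the $g_i$ are slices and $\delta_i\leq1$. It is a \emph{blow-up} if $\delta_i\to0$. Tangent cones of limit spaces are blow-ups. A point is \emph{regular} if it has a Euclidean tangent cone. By volume convergence and Proposition~\ref{epsreg}, the regular set is open and the convergence is smooth there. Proposition~\ref{epsreg} passes to limit spaces, so the same holds for convergence to tangent cones.

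\begin{prop}\label{codim}
The singular set of a limit space has Hausdorff dimension at most $N-4$.
\end{prop}
\begin{proof}
Assume first that $S$ is simply connected. We have $\Ric(\omega)=d(m\eta-\frac12d^cu)$. So the connection on the transverse canonical bundle differs from a flat unitary connection by a bounded one-form. A parallel section of the flat connection is a horizontal $(n,0)$-form $\Theta$ with $|\Theta|=1$ and $|\nabla\Theta|\leq C$. On the regular set of a blow-up, the normalized tensors $\xi,\Phi,\Theta$ converge to parallel tensors. Hence the holonomy lies in $SU(n)\subset SO(N)$, and the metric is Ricci-flat.

Let $k$ be maximal such that some blow-up is a singular cone $\R^k\times C(\Sigma)$. (If there is none, there is nothing to prove.) By Theorem~\ref{kato}(iii) it suffices to show that $k\leq N-4$. Tangent cones off the axis split off $\R^{k+1}$, so those points are regular and $\Sigma$ is a closed Einstein manifold.

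If $k\geq N-3$, then $\Sigma$ is a point, a circle of length less than $2\pi$, or $\R P^2$. The first case is excluded by the last statement of Theorem~\ref{kato}(iii). In the other two, the holonomy contains an element whose fixed space has codimension two or three. But the fixed space of a nontrivial element of $SU(n)$ has real codimension at least four.

In general, apply this to the lifted flows on the finite universal cover. The covering maps converge to a surjective $1$-Lipschitz map of limit spaces. Near the image of a regular point the curvatures are bounded, and by Proposition~\ref{noncollapse} the injectivity radii are then bounded below. So regular points map to regular points, and the dimension bound descends.
\end{proof}

The upper volume bound now shows that compact subsets of the singular set have zero capacity. That is, there are cutoff functions $\chi_j$ vanishing near such a set, with $\chi_j\to1$ almost everywhere and $\int|\nabla\chi_j|^2\to0$.

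\begin{Lemma}\label{completion}
If $Z$ is a limit of slices, then $Z_\reg$ is connected and $Z$ is its metric completion.
\end{Lemma}
\begin{proof}
By Theorem~\ref{kato}(i), for each $\delta>0$ the space $Z$ has an $RCD$ structure whose distance lies between $d$ and $(1+\delta)d$, and whose measure is comparable to $\cH^N$. Let $f$ be bounded and locally $1$-Lipschitz on $Z_\reg$. The functions $\chi_jf$ show that $f\in W^{1,2}(Z)$, with weak gradient at most $1$. By the Sobolev-to-Lipschitz property of $RCD$ spaces, $f$ is $(1+\delta)$-Lipschitz for $d$. Apply this to the intrinsic distance from a point of $Z_\reg$, truncated at $\operatorname{diam}Z+1$, and let $\delta\to0$.
\end{proof}

Call a sequence of slices $g_{\sigma_i}(t_i)$ \emph{admissible} if $t_i\to\infty$ and $\dot a\to0$ along it. We claim that
\begin{equation}\label{add}
|\ddot a|\leq C .
\end{equation}
Indeed, differentiate the last formula in \eqref{evol}. The term containing $\dot\omega$ is bounded by Lemma~\ref{form} with $\phi=1$. The others are bounded by Proposition~\ref{perelman}, once we write $\langle\bar\partial\dot u,\bar\partial u\rangle=\langle\dot u,Lu\rangle$. As $a$ is bounded and monotone, \eqref{add} shows that for fixed $\sigma$ every sequence $t_i\to\infty$ is admissible.

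\begin{prop}\label{soliton}
Put $v=\kappa\hat u-Lu=\dot u-|\partial u|^2$. Along an admissible sequence,
\[
\|v\|+\|\bar\nabla\bar\nabla u\|\to0 .
\]
Hence $\Ric^T+\nabla^T\nabla^Tu=\kappa g^T$ on the regular set of any limit.
\end{prop}
\begin{proof}
Pass to a subsequence converging to $Z$. The potentials converge smoothly on $Z_\reg$, since $\Delta u=2n\kappa-R^T$. By Lemma~\ref{bochner}, the form $Q(f,h)=\langle(L-\kappa)f,h\rangle$ is nonnegative on basic functions of mean zero. Also $Q(\hat u,\hat u)=\dot a$.

Given a smooth real function $\chi$ on $S$, let $\chi'$ be its average over the closure of the Reeb flow, minus its mean. As $v$ is basic with mean zero,
\[
\Big|\int v\chi\,d\mu\Big|=|Q(\hat u,\chi')|\leq\dot a^{1/2}\|\nabla\chi\| .
\]
So the limit of $v$ on $Z_\reg$ is zero. Since $v$ is bounded and volumes converge, $\|v\|\to0$. Finally, Lemma~\ref{bochner} gives $\|\bar\nabla\bar\nabla u\|^2=-\langle Lu,v\rangle\to0$.
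\end{proof}

\section{The Limit Cone}

In this section $Z$ is the limit of an admissible sequence, and we pass to subsequences freely. We use the same letters for the limits of $u,\mu,\nu,\Omega$. The cone $C(Z_\reg)$, taken without its vertex, is K\"ahler.

\subsection{Holomorphic functions}
Elements of $\cO_\lambda$ are eigenfunctions on $S$. The heat kernel bounds therefore give
\begin{equation}\label{sup}
\sup|f|+(1+\lambda)^{-1}\sup|\nabla f|\leq C(1+\lambda)^{N/2}\|f\| .
\end{equation}
So orthonormal bases of $\cO_\lambda$ converge uniformly to an orthonormal basis of a space $\cA_\lambda$ of Lipschitz functions on $Z$. We regard $\cA=\bigoplus\cA_\lambda$ as a ring of functions on $C(Z)$, holomorphic on $C(Z_\reg)$. It is a domain by Lemma~\ref{completion}, and it has the same Hilbert function as $\cO$. Let $\overline\cA$ be its closure in $L^2(e^{-r^2}\nu)$, with norm $\|\cdot\|_*$. On $\cA_\lambda$ we have $\|F\|_*^2=\frac12\Gamma(\lambda+m)\|f\|^2$.

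\begin{Lemma}\label{hormander}
\
\begin{enumerate}
\item[(i)] For $\phi\in C_c^\infty(C(Z_\reg))$ there is $F\in\overline\cA$ with $\|\phi-F\|_*\leq\|\bar\partial\phi\|_*$.
\item[(ii)] A holomorphic function of weight $\lambda\geq0$ on $C(Z_\reg)$ which is bounded on $Z_\reg$ lies in $\cA_\lambda$.
\item[(iii)] For $F\in\overline\cA$, the supremum and the local Lipschitz constant of $|F|e^{-r^2/2}$ on $\{r\geq2\}$ are at most $C\|F\|_*$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The manifold $Y^*$ carries a complete K\"ahler metric, and the curvature of $e^{-r^2}\nu$ is $2\omega_Y$. So (i) holds on each smooth cone by H\"ormander's estimate \cite{Dem}. Transplant $\phi$ to these cones. By \eqref{sup}, the homogeneous expansions of the resulting holomorphic functions converge uniformly on bounded sets, to an element of $\overline\cA$. Fatou's lemma gives (i). Part (ii) follows by applying (i) to cutoffs of the function.

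It suffices to prove (iii) on the smooth cones. The function $s=Fe^{-r^2/2}$ is holomorphic for the connection $\nabla=d-iA$, where $A=\frac12d^cr^2$. The curvature of this connection is parallel. As in \cite[Proposition 2.1]{DS1}, we have $\nabla^*\nabla s=2ms$ and
\[
\Delta|s|\geq-C|s|,\qquad\Delta|\nabla s|\geq-C(1+|\Ric|)|\nabla s| .
\]
By Theorem~\ref{kato}(i) and Proposition~\ref{noncollapse}, unit balls centred in $\{r\geq2\}$ satisfy a uniform Sobolev inequality. Integrating Lemma~\ref{form} in $r$ gives
\[
\int|\Ric|\phi^2\leq\delta\int|\nabla\phi|^2+C\delta^{-1}\int\phi^2
\]
for $\delta\leq1$ and $\phi$ supported in such a ball. Moser iteration therefore bounds $|s|$ and $|\nabla s|$.
\end{proof}

\begin{Lemma}\label{separate}
The ring $\cA$ separates the points of $C(Z)$.
\end{Lemma}
\begin{proof}
Let $x\neq x'$ with $r(x)\geq r(x')$, and write $kx$ for the dilation of $x$. A tangent cone at $x$ is a limit of $(C(Z),k_jx)$ with $k_j\to\infty$. It is the product of $\R$ with a tangent cone of $Z$, so it is a metric cone. Let $\varrho$ be its radial function. The K\"ahler form on its regular part is $\frac14dd^c\varrho^2$, and $e^{-\varrho^2/2}$ is holomorphic for $d-iA_0$, where $A_0=\frac12d^c\varrho^2$.

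Given $\epsilon>0$, Proposition~\ref{codim} provides a cutoff function $\chi$ with
\[
\int\big(|\nabla\chi|^2+(1-\chi)^2\big)e^{-\varrho^2}<\epsilon^2 .
\]
We may take it to be supported in $U=[\varrho_1,\varrho_2]\times\Sigma$, where $\Sigma$ is a compact smooth domain in the regular part of the link. Any fixed annulus over $\Sigma$ embeds near $k_jx$ for large $j$, and $dA\to dA_0$ on it. So $A-A_0=\beta_j+o(1)$ with $\beta_j$ closed.

Replacing $k_j$ by $\sqrt l\,k_j$ multiplies $[\beta_j]\in H^1(\Sigma,\R)$ by $l$. By Dirichlet's approximation theorem, an integer $l$ bounded in terms of $U$ and $\epsilon$ brings this class as close to $2\pi H^1(\Sigma,\mathbb Z)$ as we need. After a gauge transformation on $U$ we then have $|A-A_0|<\epsilon$.

Applying Lemma~\ref{hormander}(i) to $\chi e^{-\varrho^2/2}$ in this gauge, we find $F\in\overline\cA$ such that $|F|e^{-r^2/2}$ is $C\epsilon$-close to $\chi e^{-\varrho^2/2}$ in $L^2$. Take $\epsilon$ small and $j$ large. By Lemma~\ref{hormander}(iii) and non-collapsing, $|F|e^{-r^2/2}\geq\frac12$ at $k_jx$. Similarly $|F|e^{-r^2/2}\leq\frac14$ at $k_jx'$ if $x'$ is not the vertex, while $|F|\leq C$ at the vertex. In both cases $F(k_jx)\neq F(k_jx')$. So some homogeneous component of $F$ separates $x$ from $x'$.
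\end{proof}

\subsection{The algebraic structure}

\begin{prop}\label{variety}
The ring $\cA$ is finitely generated, and $V=\operatorname{Spec}\cA$ is normal with log terminal singularities. The natural map $\Psi:C(Z)\to V$ is a homeomorphism, and it maps $C(Z_\reg)$ biholomorphically onto $V_\reg\setminus\{0\}$.
\end{prop}
\begin{proof}
By Lemma~\ref{separate}, finitely many homogeneous elements have no common zero on $Z$. Taking powers, we may assume that they have the same degree $d$. The Hilbert function shows that the ring they generate has dimension at most $m$. By Noether normalization, $m$ general linear combinations $h=(h_1,\dots,h_m)$ have no common zero on $Z$.

Let $F\in\cA$ have degree $e$. Approximate $h$ and $F$ by elements $h^{(i)}$ and $F_i$ of $\cO$ of the same degrees. Then $|F_i|\leq C|h^{(i)}|^{e/d}$ on $\{r_i=1\}$, and hence on $Y$ by homogeneity. The map $h^{(i)}:Y\to\C^m$ is finite, and its degree $d'$ is determined by the Hilbert function. The coefficients of the characteristic polynomial of $F_i$ are polynomials on $\C^m$ of bounded degree, uniformly bounded on the unit ball. The same holds for finite sums of such $F$.

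In the limit, every element of $\cA$ satisfies a monic equation of degree $d'$ over $\C[h]$. So the fraction field of $\cA$ is finite over that of $\C[h]$, and $\cA$ is a finite $\C[h]$-module. A homogeneous fraction which is integral over $\cA$ is bounded on $Z_\reg$. It is thus holomorphic, and it lies in $\cA$ by Lemma~\ref{hormander}(ii). Hence $V$ is normal, of dimension $m$.

The map $\Psi$ is proper and injective, and it is locally Lipschitz away from the vertex. On $C(Z_\reg)$ it is an injective holomorphic map to a normal space of the same dimension, hence an open embedding. Let $K$ be the image of the complement of $C(Z_\reg)$. Then $K$ is closed and has Hausdorff dimension at most $2m-4$, so $V_\reg\setminus K$ is connected. The image of $C(Z_\reg)$ is open and closed in this set. Therefore $\Psi$ has dense image, and it is a homeomorphism.

Both $\Omega$ and $\Omega^{-1}$ extend across $K$ to $V_\reg$. As $|\Omega|^{2/q}=\nu$ has locally finite mass on $V$, the singularities are log terminal.

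Finally, work in coordinates near a point of $V_\reg\setminus\{0\}$. Off $K$, the cone metric dominates a multiple of the Euclidean metric, since $\Psi$ is Lipschitz. Its volume form is $e^u|\Omega|^{2/q}$, so the two metrics are equivalent. Thus $u$ is Lipschitz in these coordinates. Also $r^2$ has bounded complex Hessian, and it solves a Monge-Amp\`ere equation with positive Lipschitz right hand side. Such a solution is $C^{2,\alpha}$ by \cite{W2}. The metric therefore extends continuously across $K$, and by Lemma~\ref{completion} the point is regular.
\end{proof}

\begin{Lemma}\label{generation}
There is $\lambda_0$ such that $\cO$, and the ring $\cA$ of every admissible limit, are generated in weights at most $\lambda_0$.
\end{Lemma}
\begin{proof}
We first show that one degree $d$ works for all limits in the preceding proof. Otherwise, for each $j$ there is a limit $Z$ on which the elements of degree $j!$ have a common zero. All elements of degree between $1$ and $j$ vanish at that point. A diagonal sequence is then admissible and contradicts Lemma~\ref{separate}.

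Log terminal singularities are Cohen-Macaulay, so $\cA$ is free over $\C[h]$. The degrees of a basis are determined by $d$ and the Hilbert function.
\end{proof}

\section{The Valuation Defined by the Flow}

\subsection{The soliton vector field}
Let $H_t$ be the $L^2(\mu)$ inner product on $\cO_\lambda$ at time $t$, and put $\ell=\lambda+m$. By \eqref{evol}, $\partial_t(r^{-2\lambda}d\mu)=-2\ell\hat u\,r^{-2\lambda}d\mu$. Hence
\begin{equation}\label{Hdot}
\dot H_t=-H_t(D_t\,\cdot,\cdot),\qquad D_tf=2\ell P(\hat uf).
\end{equation}
Consider the $(1,0)$ vector field $X$ on the cone which acts on functions of weight $\lambda$ by
\[
Xf=g^{j\bar k}u_{\bar k}\nabla_jf+2\lambda\hat uf .
\]
It is the sum of the transverse $(1,0)$ gradient of $u$ and $\hat u(r\partial_r-i\xi)$.

\begin{Lemma}\label{slow}
Fix $\lambda$. Along an admissible sequence, the operator norms of $X-D:\cO_\lambda\to L^2(\mu)$ and of $\dot D:\cO_\lambda\to\cO_\lambda$ tend to zero.
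\end{Lemma}
\begin{proof}
Let $f,h\in\cO_\lambda$ have unit norm at the given time. For a real basic function $b$, integration by parts gives
\begin{equation}\label{ibp}
\int b\,(Xf)\bar h\,d\mu=\int\big(b(2\ell\hat u-v)-g^{j\bar k}b_ju_{\bar k}\big)f\bar h\,d\mu .
\end{equation}
With $b=1$ this shows that $PXf-Df\to0$. Since $\nabla_{\bar l}\nabla_jf=-2\lambda g_{j\bar l}f$, we have $\nabla_{\bar l}Xf=g^{j\bar k}u_{\bar k\bar l}\nabla_jf$. This tends to zero in $L^2$ by \eqref{sup} and Proposition~\ref{soliton}. So $Xf-PXf\to0$ by Lemma~\ref{bochner}, which proves the first claim.

Differentiating \eqref{Hdot} gives $H(\dot Df,h)=H(D^2f,h)-\ddot H(f,h)$, where
\[
\ddot H(f,h)=2\ell\int\big(2\ell\hat u^2-|\partial u|^2-v+\dot a\big)f\bar h\,d\mu .
\]
On the other hand $H(D^2f,h)=2\ell\int\hat u\,(Xf)\bar h\,d\mu+o(1)$. By \eqref{ibp} with $b=\hat u$, the two expressions differ by $o(1)$.
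\end{proof}

On an admissible limit, $X$ is therefore a derivation of $\cA$ which is self-adjoint on each $\cA_\lambda$. The automorphisms $e^{isX}$ of $V$ are the flow of $\zeta=2\operatorname{Re}(iX)$, and
\[
\zeta r=0,\qquad \eta(\zeta)=2\hat u .
\]
Let $\T$ be the compact torus generated by $\xi$ and $\zeta$, with Lie algebra $\mathfrak t$. It preserves the Sasaki structure and $u$. Define $\theta:Z_\reg\to\mathfrak t^*$ by $\langle\theta,\zeta'\rangle=\eta(\zeta')$.

Take an orthonormal basis $f_j$ of $\cA$ consisting of $\T$-eigenfunctions, with characters $\alpha_j\in\mathfrak t^*$ and weights $\lambda_j$. By finite generation, the convex hull of the points $\alpha_j/\lambda_j$ with $\lambda_j>0$ is a polytope $\mathcal P$. For large $k$ set
\[
c_j=\frac{2e^{-k}k^{\lambda_j}}{\Gamma(\lambda_j+m)}\quad\text{if }|\lambda_j-k|\leq k^{2/3},\qquad c_j=0\quad\text{otherwise}.
\]

\begin{Lemma}\label{szego}
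As $k\to\infty$, the functions $\sum c_j|f_j|^2$ are uniformly bounded and converge pointwise on $Z_\reg$ to $\pi^{-m}e^u$. Moreover $\theta$ takes values in $\mathcal P$, and for every continuous function $\psi$ on $\mathcal P$,
\[
\sum c_j\int|\psi(\alpha_j/\lambda_j)-\psi(\theta)|\,|f_j|^2d\mu\to0,\qquad
\sum c_j\psi(\alpha_j/\lambda_j)\to\pi^{-m}\int\psi(\theta)\,dV .
\]
\end{Lemma}
\begin{proof}
By \eqref{sup} and Stirling's formula, removing the restriction on $\lambda_j$ changes $\sum c_j|f_j|^2$ by $o(1)$ uniformly. The unrestricted sum at $p$ equals
\[
\sup\big\{e^{-k}|F(\sqrt k,p)|^2:\ F\in\overline\cA,\ \|F\|_*=1\big\},
\]
which is bounded by Lemma~\ref{hormander}(iii).

Let $p$ be regular. Around $(\sqrt k,p)$ the cone converges smoothly to $\C^m$, the connection converges to the standard one up to gauge, and $u$ converges to $u(p)$. In this model the supremum is $\pi^{-m}e^{u(p)}$. Taking limits of extremal functions gives the upper bound. Applying Lemma~\ref{hormander}(i) and interior estimates to the Gaussian, cut off on a large ball, gives the lower bound.

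The eigenvalue equation shows that the horizontal gradient satisfies $\|\nabla^hf_j\|^2\leq C\lambda_j$. For $\zeta'\in\mathfrak t$ we have $|\langle\alpha_j-\lambda_j\theta,\zeta'\rangle f_j|\leq|\zeta'|\,|\nabla^hf_j|$. So for compact $K\subset Z_\reg$,
\[
\sum c_j\int_K|\alpha_j/\lambda_j-\theta|^2|f_j|^2d\mu\leq C_K/k .
\]
The remaining assertions follow from this and the first one, since $\mu(Z\setminus K)$ can be made arbitrarily small.
\end{proof}

\begin{Lemma}\label{countable}
For each $\lambda$, the spectrum of $X$ on $\cA_\lambda$ takes only countably many values as $Z$ ranges over the admissible limits.
\end{Lemma}
\begin{proof}
Let $q\alpha_\Omega$ be the character of $\T$ on $\Omega$. For $\zeta'\in\mathfrak t$, the field $-J\zeta'$ expands $\nu$ at the rate $2\alpha_\Omega(\zeta')$. It changes $\log r$ at the bounded rate $\eta(\zeta')$. Differentiating the $\nu$-volume of $\{r<1\}$ along its flow gives $\alpha_\Omega(\zeta')=m\int\eta(\zeta')\,d\mu$. So $\zeta$ lies in $\ker\alpha_\Omega$, and it is a critical point there of
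\[
\zeta'\mapsto\int e^{-\langle\theta,\zeta'\rangle/2}\,dV .
\]
This function is strictly convex, since $\eta(\zeta')\equiv0$ forces $\zeta'=0$. By Lemma~\ref{szego} it is determined by the $\T$-graded Hilbert function of $\cA$.

Embed $V$ using the $f_j$ of weight at most $\lambda_0$. Then $\zeta$ is determined by a subtorus of the diagonal torus, a character of it, and a multigraded Hilbert function. The last is that of a monomial ideal, so there are only countably many such data.
\end{proof}

Now fix $\sigma$. The ordered eigenvalues of $D_t$ on $\cO_\lambda$ form a bounded continuous path. Its set of limit points is connected and countable, so the path converges. We can then apply the following lemma, in the spirit of \cite{CSW}, which is proved in the appendix.

\begin{Lemma}\label{ode}
Let $H_t$ be inner products on a finite dimensional space $E$ with $\dot H_t=-H_t(D_t\cdot,\cdot)$. Suppose that $|\dot D_t|_{H_t}\to0$, and that the eigenvalues of $D_t$ converge, with distinct limits $b_1>\dots>b_p$. Then
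\[
w(f)=-\lim_{t\to\infty}t^{-1}\log H_t(f,f)
\]
exists for $f\neq0$ and is one of the $b_k$.

Choose any splitting $E=\bigoplus E_k$ with $\{w\geq b_k\}=E_1\oplus\dots\oplus E_k$, and let $\Lambda=b_k$ on $E_k$. Then the $E_k$ are asymptotically $H_t$-orthogonal, and $|D_t-\Lambda|_{H_t}\to0$. These limits are uniform over a compact continuous family of paths, provided the hypotheses hold uniformly and $w$ is the same for all of them.
\end{Lemma}

We obtain a function $w$ on the nonzero homogeneous elements of $\cO$, with $|w|\leq C\lambda$ on $\cO_\lambda$. It satisfies
\begin{equation}\label{valuation}
w(fh)=w(f)+w(h).
\end{equation}
Indeed, as $t\to\infty$ the ratio $\|fh\|/(\|f\|\|h\|)$ is bounded above by \eqref{sup}. It is bounded below because every limit ring is a domain.

\subsection{Independence of the initial metric}

\begin{prop}\label{independent}
The function $w$ and the number $\lim_{t\to\infty}a(t)$ do not depend on $\sigma$.
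\end{prop}
\begin{proof}
Consider two flows, with radial functions $r_t,r'_t$ and valuations $w,w'$. In each $\cO_\lambda$ choose a basis adapted to both filtrations. Call the resulting elements $e_j$, and put
\[
x_j=w(e_j),\qquad y_j=w'(e_j),\qquad \hat x_j=\frac{x_j}{2\lambda_j},\qquad\hat y_j=\frac{y_j}{2\lambda_j}.
\]
Among the $e_j$ with given $(\lambda_j,x_j)$, apply the Gram-Schmidt process for $H_t$ in order of decreasing $y_j$. This gives functions $F_j$, depending on $t$, with $w'(F_j)\geq y_j$. Fix a limit $Z$ of the first flow. By Lemma~\ref{ode}, the $F_j$ subconverge to an orthonormal basis $f_j$ of $\cA$ with $Xf_j=x_jf_j$. Since $\eta(\zeta)=2\hat u$, Lemma~\ref{szego} gives, as $k\to\infty$,
\begin{equation}\label{diag}
\sum c_je^{-\hat x_j}\to\pi^{-m}e^{\lim a},\qquad
\sum c_j\hat x_je^{-\hat x_j}\to\pi^{-m}\int\hat ue^{-\hat u}dV=0 .
\end{equation}
In particular $w$ determines $\lim a$, and it remains to prove that $w=w'$.

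\emph{Step 1.} Fix $k$ large, and then $t$ large in our sequence. The $F_j$ with $c_j\neq0$ have no common zero on $Y^*$, by \eqref{lower} below. For $s\in\R$ define $\psi_s$ on $Y^*$ by
\[
\sum p_j=1,\qquad p_j=c_je^{sy_j}|F_j|^2e^{-2\lambda_j\psi_s}.
\]
Then $\psi_s=\log r_t+\phi_s$ with $\phi_s$ basic. Regard $s$ as the real part of a complex variable, and apply $\ddb$ in all the variables. Off the zeros of the $F_j$ we get
\[
2\Big(\sum\lambda_jp_j\Big)\ddb\psi=\sum p_j\,i\partial\log p_j\wedge\bar\partial\log p_j\geq0 .
\]
So $\psi$ is jointly plurisubharmonic.

It follows, as in \cite{Ber}, that $I(s)=-\log\int e^{-\kappa\phi_s}d\mu_t$ is convex. To see this, we may replace $\phi_s$ by $(1-\epsilon)\phi_s$ and then let $\epsilon\to0$. Now $r_te^{\phi_s}$ defines a Sasaki metric, for which $\ddot\phi_s\geq|\bar\partial\dot\phi_s|^2$. Its probability measure $\tilde\mu$ is proportional to $e^{-\kappa\phi_s}\mu_t$. By Lemma~\ref{bochner},
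\[
I''=\kappa\int\ddot\phi_s\,d\tilde\mu-\kappa^2\operatorname{Var}_{\tilde\mu}(\dot\phi_s)\geq0 .
\]

As $s\to\infty$, \eqref{sup} and $w'(F_j)\geq y_j$ give $e^{sy_j}|F_j|^2\leq e^{o(s)}$ on $\{r'_s=1\}$. Thus $\psi_s\leq\log r'_s+o(s)$. We have $e^{-I(s)}=\kappa\,\nu\{\psi_s<0\}$, while $\nu\{r'_s<1\}$ is constant. Hence $I(s)\leq o(s)$, and convexity gives $I'(0)\leq0$. Letting $t\to\infty$, we obtain on $Z$
\begin{equation}\label{slope}
\int\frac{\sum y_jp_j}{2\sum\lambda_jp_j}\,e^{-\kappa\phi_0}\,d\mu\leq0,\qquad p_j=c_j|f_j|^2e^{-2\lambda_j\phi_0},\qquad\sum p_j=1 .
\end{equation}

\emph{Step 2.} We let $k\to\infty$. Take finitely many homogeneous elements of positive weight with no common zero on $Z$. Each has a power whose weight is within a bounded distance of $k$. Therefore
\begin{equation}\label{lower}
\sum c_j|f_j|^2\geq C^{-k}\quad\text{on }Z .
\end{equation}
So $\phi_0\geq-C$, and the integrand in \eqref{slope} is uniformly bounded. At a regular point, Lemma~\ref{szego} gives $\phi_0=O(1/k)$. Hence $e^{-2(\lambda_j-k)\phi_0}\to1$ there, uniformly over the $j$ with $c_j\neq0$. The integrand therefore differs from the bounded function $\pi^me^{-u}\sum c_j\hat y_j|f_j|^2$ by a term which tends to zero pointwise on $Z_\reg$. By dominated convergence and Lemma~\ref{szego},
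\[
\limsup_{k\to\infty}\sum c_j\hat y_je^{-\hat x_j}\leq0 .
\]
This inequality and \eqref{diag} also hold with the two flows interchanged. Combining the four statements gives
\[
\limsup_{k\to\infty}\sum c_j(\hat x_j-\hat y_j)(e^{-\hat y_j}-e^{-\hat x_j})\leq0 .
\]
The numbers $\hat x_j,\hat y_j$ are bounded, so $\sum c_j(\hat x_j-\hat y_j)^2\to0$.

\emph{Step 3.} Suppose that $w(f)>w'(f)$ for some $f\in\cO_\lambda$. Fix a small $\delta>0$ and put $l=\lfloor(1-\delta)k/\lambda\rfloor$. If $|\lambda'-\delta k|\leq\sqrt k$, then by \eqref{valuation} every nonzero element of $f^l\cO_{\lambda'}$ satisfies
\[
w\geq lw(f)-C\delta k,\qquad w'\leq lw'(f)+C\delta k .
\]
Since our basis is adapted to both filtrations, at least $\dim\cO_{\lambda'}$ of the $e_j$ of weight $l\lambda+\lambda'$ satisfy both inequalities. For small $\delta$ these have $\hat x_j-\hat y_j\geq c>0$.

Counting monomials in $m$ algebraically independent homogeneous elements shows that the sum of these dimensions is at least $ck^{m-1/2}$. For the corresponding $j$, Stirling's formula gives $c_j\geq ck^{1/2-m}$. This contradicts Step 2. By symmetry, $w=w'$.
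\end{proof}

\section{Uniqueness of the Limit}

We need one more known result. It rests on Berndtsson's theorem \cite{Ber} and its extensions in \cite{BBEGZ,BWN}.

\begin{Theorem}[{\cite[Theorem 1.6 and \S3]{HL1}}]\label{hanli}
Let $(M,B)$ be an $n$-dimensional klt log Fano pair with a torus action, and let $\mathsf g$ be a smooth positive function on the moment polytope. Suppose there is a bounded, invariant, positively curved metric $\phi$ on $-(K_M+B)$ solving
\[
\mathsf g(\mathbf m_\phi)(dd^c\phi)^n=c\,e^{-\phi},
\]
where $\mathbf m_\phi$ is the moment map and $c>0$ is a constant. Then the identity component of the group of automorphisms of $(M,B)$ commuting with the torus is reductive. It acts transitively on the solutions modulo constants.
\end{Theorem}

\begin{Lemma}\label{rigid}
For an admissible limit, the group of automorphisms of $(V,\xi,X)$ is reductive. If two admissible limits have isomorphic triples $(V,\xi,X)$, then some isomorphism also preserves $r$.
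\end{Lemma}
\begin{proof}
We change the Reeb field, as in \cite{AJL}. Let $\xi'\in\mathfrak t$ generate the circle action defined by $\deg$. The quotient $M=(V\setminus\{0\})/\C^*$, with its branch divisor $B$, is a klt log Fano pair \cite{Kol}. The identity component of $\operatorname{Aut}(V,\xi,X)$ is a central extension by $\C^*$ of the group in Theorem~\ref{hanli}.

By Lemma~\ref{szego}, $b=\eta(\xi')$ lies between two positive constants. So there is a continuous function $r'$ on $V$ which equals $1$ on $Z$ and is homogeneous of degree one for $-J\xi'$. On $Z_\reg$ we have $\eta'=d^c\log r'=\eta/b$. Thus $r'$ defines a continuous invariant metric $\phi$ on $-(K_M+B)$. It is positively curved over $V_\reg$, and hence everywhere by normality.

Let $dV'=b^{-m}dV$ be the contact volume form of $\eta'$. On $Z_\reg$,
\[
\iota_{-J\xi'}\nu=b\,e^{-u}dV=b^{m+1}e^{-u}dV',\qquad b=\frac1{\eta'(\xi)},\qquad\hat u=\frac{\eta'(\zeta)}{2\eta'(\xi)} .
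\]
Up to constants, $\iota_{-J\xi'}\nu$ and $dV'$ descend to $e^{-\phi}$ and $(dd^c\phi)^n$. Neither measure charges proper analytic subsets. So $\phi$ solves the equation of Theorem~\ref{hanli} with
\[
\mathsf g(p)=\langle p,\xi\rangle^{-m-1}\exp\Big(-\frac{\langle p,\zeta\rangle}{2\langle p,\xi\rangle}\Big),\qquad\langle p,\xi'\rangle=1 .
\]
This weight depends only on $(V,\xi,X)$. Moreover $\phi$ determines the set $\{r=1\}$, and hence $r$. Both assertions follow.
\end{proof}

The last ingredient is a form of Luna's slice theorem, used in the same way in \cite{DS2}. It is proved in the appendix.

\begin{Lemma}\label{slice}
Let a reductive group $G$ act linearly on a projective space. Let $x$ be a point with reductive stabilizer $G_x$ in the closure of an orbit $O$. Then every $x'\in\overline O\setminus Gx$ sufficiently near $x$ has $\dim G_{x'}<\dim G_x$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
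By Proposition~\ref{independent} and Dini's theorem, $a$ converges uniformly in $\sigma$. By \eqref{add}, \emph{every} sequence $g_{\sigma_i}(t_i)$ with $t_i\to\infty$ is then admissible. In view of \S4 and \S5, it suffices to show that all their limits are isomorphic and are flat degenerations of $Y$.

Let $E=\bigoplus_{0<\lambda\leq\lambda_0}\cO_\lambda$. The hypotheses of Lemma~\ref{ode} hold uniformly in $\sigma$, by Lemmas~\ref{slow} and~\ref{countable} and the connectedness of $[0,1]\times[T,\infty)$. Fix a graded splitting of the common filtration, with its operator $\Lambda$. Let $G\subset GL(E)$ be the group preserving the grading and commuting with $\Lambda$. Fix an inner product for which the pieces are orthogonal, and let $K\subset G$ be the unitary subgroup.

Graded ideals of $\operatorname{Sym}E$ with the Hilbert function of $\cO$ form a projective scheme, which embeds equivariantly in a product of Grassmannians \cite{HS}. We regard it as a subset of $\mathbb P(\mathbb V)$, for a representation $\mathbb V$ of $G$. Let $[y]$ be the ideal of $Y$.

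Let $C_{\sigma,t}\in G$ be the positive square root of the block diagonal part of $H_{\sigma,t}$. Let $\mathcal L$ be the set of limit points of $C_{\sigma,t}[y]$ as $t\to\infty$, with $\sigma$ arbitrary. This set is compact and connected. By Lemma~\ref{ode}, $C_{\sigma,t}^{-1}$ is asymptotically an isometry onto $(E,H_{\sigma,t})$.

So along a subsequence converging to $Z$, these maps converge to an isometry from $E$ onto $\bigoplus_{0<\lambda\leq\lambda_0}\cA_\lambda$ which carries $\Lambda$ to $X$. The limit of the ideals is contained in the ideal of $V$. By Lemma~\ref{generation} the two have the same Hilbert function, so they are equal. Thus every limit cone is a flat degeneration of $Y$ represented in $\mathcal L$, and every point of $\mathcal L$ arises in this way. By Lemma~\ref{rigid}, each $x\in\mathcal L$ has reductive stabilizer, and
\begin{equation}\label{orbit}
\mathcal L\cap Gx=\mathcal L\cap Kx .
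\end{equation}

Lemma~\ref{ode} also gives $C_{\sigma,t}=e^{-t\Lambda/2}B_{\sigma,t}$, where $B_{\sigma,t}\in G$ and $\|B_{\sigma,t}^{\pm1}\|\leq e^{o(t)}$ uniformly. Decompose $y$ into eigenvectors of $\Lambda$, and let $y_0$ be the nonzero component with the smallest eigenvalue. Then $|C_{\sigma,t}(y-y_0)|=o(|C_{\sigma,t}y_0|)$. Hence $\mathcal L\subset\overline{G[y_0]}$.

Choose $x\in\mathcal L$ with $\dim G_x$ minimal. The set \eqref{orbit} is open in $\mathcal L$ by Lemma~\ref{slice}, and it is closed because $K$ is compact. So $\mathcal L\subset Kx$. By Lemma~\ref{rigid}, all the limits have isomorphic Sasaki structures on their regular sets. By Lemma~\ref{completion}, they are isometric.
\end{proof}

\section{Appendix}

We collect here the proofs of three lemmas which do not involve the flow.

\begin{proof}[Proof of Lemma~\ref{bochner}]
Locally, $f$ is a section of a Hermitian holomorphic line bundle of curvature $2\lambda\omega$ over the leaf space, and $Lf=-g^{j\bar k}(\nabla_j-u_j)\nabla_{\bar k}f$. Commuting derivatives gives
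\[
\nabla_{\bar l}Lf=-g^{j\bar k}(\nabla_j-u_j)\nabla_{\bar k}\nabla_{\bar l}f+g^{j\bar k}\big(R^T_{j\bar l}+u_{j\bar l}+2\lambda g_{j\bar l}\big)\nabla_{\bar k}f .
\]
The last bracket equals $2(\lambda+m)g_{j\bar l}$. Pair with $\bar\partial_bf$ and integrate. The integrands are basic, so the transverse divergence theorem applies and yields the identity.

On functions of weight $\lambda$, the operator $L$ agrees with an elliptic operator on $S$, so its spectrum is discrete. Its kernel is $\cO_\lambda$. By the identity, its nonzero eigenvalues are at least $2(\lambda+m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{ode}]
Let $\Pi_k(t)$ be the spectral projection of $D_t$ for the eigenvalues near $b_k$. The resolvent formula gives $|\dot\Pi_k|_{H_t}\to0$. So, with norms taken in $H_t$,
\[
\frac d{dt}|\Pi_kf|^2=-b_k|\Pi_kf|^2+o(1)|f|^2 .
\]
Put $\vartheta_k=\sum_{j>k}|\Pi_jf|^2/|f|^2$ for $1\leq k<p$. Then
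\[
\dot\vartheta_k\geq\gamma\vartheta_k(1-\vartheta_k)-\delta(t),
\]
where $\gamma>0$ is the smallest gap and $\delta(t)$ decreases to zero. Set $\epsilon(t)=4\delta(t)/\gamma$, and choose $t_0$ with $\epsilon(t_0)<1/4$. If $\vartheta_k>\epsilon$ at some time after $t_0$, then this inequality persists and $\vartheta_k\to1$. Otherwise $\vartheta_k\leq\epsilon(t)$ for all $t\geq t_0$. Thus each $f\neq0$ lies asymptotically in the image of one $\Pi_k$, and $w(f)=b_k$.

The subspace $\{w\geq b_k\}$ consists of the $f$ with $\vartheta_k\leq\epsilon(t)$ for all $t\geq t_0$. The projection $\Pi_1+\dots+\Pi_k$ is injective on it. By the persistence just noted, it also contains any subsequential limit of the images of this projection as $t\to\infty$. So its dimension is the rank of the projection, and $\dim E_k=\operatorname{rank}\Pi_k$.

On $E_k\setminus\{0\}$ we have $\vartheta_k\leq\epsilon(t)$ and $\vartheta_{k-1}\to1$, with the conventions $\vartheta_0=1$ and $\vartheta_p=0$. The condition that $\vartheta_{k-1}>\epsilon$ at some time is open in $f$ and in the parameter. By compactness, the convergence is uniform in both. Hence the $H_t$-angle between $E_k$ and the image of $\Pi_k$ tends to zero uniformly, which proves the lemma.
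\end{proof}

\begin{proof}[Proof of Lemma~\ref{slice}]
Since $G_x$ is reductive, there is a $G_x$-invariant linear slice $\Sigma$ with origin $x$, complementary to the tangent space of $Gx$. The map $G\times_{G_x}\Sigma\to\mathbb P(\mathbb V)$ is \'etale on an invariant Zariski neighbourhood of the zero section. We may therefore assume that $x'\in\Sigma$, and then $\dim G_{x'}=\dim(G_x)_{x'}$.

The preimage of $O$ in that neighbourhood is a finite union of orbits. So near $x$, the set $\Sigma\cap\overline O$ lies in a finite union of closures of $G_x$-orbits, each of which contains $x$. Every $G_x$-invariant polynomial on $\Sigma$ thus takes the same value at $x'$ as at $x$. Hence $x$ lies in the closure of $G_xx'$. As $x'\neq x$, this orbit has positive dimension.
\end{proof}

\end{document}
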